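\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\qed}{\null\hfill\rule{2mm}{2mm}}
\newenvironment{proof}{\noindent{\it Proof.}\ }{\qed\medskip}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\hw{\widehat{w}}
\def\hl{\widehat{\lambda}}
\def\eps{\varepsilon}

\begin{document}

\title{{\Large{\bf Uniform polynomial approximation beyond Dirichlet's exponent
by a constant factor}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, for every large $n$,
some transcendental real number has uniform exponent of approximation by integer
polynomials of degree at most $n$ at least equal to $(1+c)n$. Thus the exponent
$2n-1$ in the version of Gel'fond's criterion due to Davenport and Schmidt cannot be
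lowered to $n+o(n)$. A similar result follows for simultaneous approximation to the
first $n$ powers of a real number.
\end{abstract}

\section{Introduction}

We write $H(P)$ for the height of a polynomial $P$, that is, for the largest modulus
of a coefficient of $P$. For a transcendental real number $\xi$ and an integer
$n \ge 1$, let $\hw_n(\xi)$ be the supremum of the real numbers $w$ such that, for
{\it every} sufficiently large $H$, some integer polynomial $P(x)$ of degree at
most $n$ satisfies
$$
H(P) \le H, \qquad 0<|P(\xi)| \le H^{-w}.
$$
This is the notation of \cite{BL}; see \cite{Bu} for a survey. We put
$$
\hw(n) := \sup_{\xi} \, \hw_n(\xi),
$$
where $\xi$ runs through the transcendental real numbers. Thus $\hw(n)$ is the
critical exponent in Gel'fond's transcendence criterion for real numbers and
polynomials of degree at most $n$.

Dirichlet's box principle gives $\hw_n(\xi) \ge n$, with equality for almost all
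$\xi$, and it is elementary that $\hw(1)=1$. The equality $\hw(2)=2$ was long
expected, but Roy \cite{Roy} discovered that $\hw(2)=(3+\sqrt5)/2$; see also
\cite{AR}. In arbitrary degree, Davenport and Schmidt \cite{DS} proved in 1969 that
$$
\hw(n) \le 2n-1 .
$$
Bugeaud and Schleischitz \cite{BS} lowered this to $2n-3/2+o(1)$, and Po\"els
\cite{Po} obtained
$$ \hw(n) \le 2n-2, \quad \mbox{for $n \ge 4$}, $$
$$ \hw(n) \le 2n-n^{1/3}/3, \quad \mbox{for large $n$}. $$
In the other direction, we know of no lower bound in the literature other than
$\hw(n) \ge n$ when $n \ge 3$, and the question whether this inequality is ever
strict for such $n$ is recorded as open in \cite{Po}.

Our purpose is to show that Dirichlet's exponent is not even asymptotically the
right one.

\begin{theorem} \label{tm1}
For every sufficiently large integer $n$, there is a transcendental real number
$\xi$ such that
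$$ \hw_n(\xi) \ge (1+10^{-44})\, n . $$
Consequently, $\hw(n)-n$ has exact order of magnitude $n$.
\end{theorem}

We have made no attempt to optimize the constant. Our method does not determine the
asymptotic behaviour of $\hw(n)/n$, and it gives nothing in small degree.

The numbers $\xi$ are explicit Engel series (with signs)
\begin{equation} \label{xi}
\xi = \frac{1}{S_1} + \frac{1}{S_1S_2} + \frac{1}{S_1S_2S_3} + \ldots ,
\end{equation}
where $|S_{g+1}|$ is comparable to $|S_g|^m$ for an integer $m$ slightly smaller
than $n$. The full construction is in Section 3. To describe it, we introduce the
linear polynomials
\begin{equation} \label{tg}
t_1(x)=x, \qquad t_{g+1}(x) = S_g\, t_g(x) - 1 \quad (g \ge 1).
\end{equation}
The height of $t_g$ is roughly $|S_g|^{1/m}$, and $t_g(\xi)$ is close to $1/S_g$.

Consider first the example $S_{g+1}=S_g^m$. In the polynomial
$$ t_{g+1}(x) - t_g(x)^m , $$
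of degree $m$ and height roughly $|S_g|$, the main terms cancel at $\xi$ and the value
is $O(S_g^{-2m})$. The exponent is almost twice Dirichlet's. In degree $n$, Pad\'e
approximation provides many more polynomials of this kind. They beat Dirichlet's
exponent by a constant factor when $H=|S_g|^h$, unless $h$ is close to a small
positive integer. The difficulty lies in these exceptional values of $h$, and above
all in $h=1$.

To deal with them we change the recurrence. For instance, when $m$ is even, the
polynomials
$$ G(T)=(m-1)+(m+1)T, \qquad R(T)=(m+1)+(m-1)T $$
are such that $(1+T)^3$ divides $G+T^mR$. Since $1+t_g=S_{g-1}t_{g-1}$, the
coefficients of
$$ t_{g+1}\,G(t_g) - t_g^m R(t_g) = S_g t_g\, G(t_g) - (G+T^mR)(t_g) $$
have the common factor $S_{g-1}^3$, provided that this number divides $S_g$. After
division, the height falls below $|S_g|$. The value at $\xi$ is small if
$S_{g+1}/S_g^m$ is the value at $1/S_g$ of a truncation of the Taylor series of
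$G/R$. We take $G$ and $R$ of degree proportional to $m$. The truncation chosen at
one step affects the exceptional values of $h$ at the next step, and to keep them
under control we use long and short truncations alternately.

The closest construction known to us is the recent one of Moshchevitin \cite{Mo}. He
finds points $(\xi,f(\xi))$ with uniform exponent greater than $2$ for any rational
polynomial $f$ of degree at least three. There too, rapidly growing convergents
supply most of the approximations, and congruence conditions create the missing one.
Engel series defined by nonlinear recurrences have been studied for their
continued fractions by Hone \cite{Ho}.

\section{Application to simultaneous approximation of the powers of a real number}

Let $\hl_n(\xi)$ be the supremum of the real numbers $\lambda$ such that, for every
sufficiently large $Y$, the inequalities
$$
|y_0| \le Y, \qquad \max_{1 \le i \le n} |y_0 \xi^i - y_i| \le Y^{-\lambda}
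$$
have a non-zero solution $(y_0,\ldots,y_n)$ in $\Z^{n+1}$. We always have
$\hl_n(\xi) \ge 1/n$. For transcendental $\xi$, Davenport and Schmidt \cite{DS}
showed that $\hl_n(\xi) \le (2+o(1))/n$, and the error term has been improved by
Po\"els and Roy \cite{PR}. The numbers of \cite{Roy} satisfy
$\hl_2(\xi)=(\sqrt5-1)/2$.

\begin{corollary} \label{cor1}
For every sufficiently large integer $N$, there is a transcendental real number
$\xi$ such that
$$ \hl_N(\xi) \ge \frac{1+10^{-89}}{N}. $$
\end{corollary}

The method of \cite{DS} gives the exponent $1+1/\hl_N(\xi)$ for approximation to $\xi$
by algebraic integers of degree at most $N+1$. By Corollary \ref{cor1}, no upper bound
for $\hl_N$ can turn this into $N-o(N)$ for all transcendental $\xi$.

\medskip

\begin{proof}
Put $c=10^{-44}$, $n=\lfloor N/(1+c/2) \rfloor$, $w=(1+c)n-1$ and
$\vartheta=(w-N)/n$. Let $\xi$ be given by Theorem \ref{tm1} in degree $n$. For large
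$H$, let ${\cal C}$ be the convex body of real polynomials
$Q(x)=q_0+\ldots+q_Nx^N$ with
$$ |Q(\xi)| \le H^{-w}, \qquad |q_1|, \ldots, |q_N| \le H . $$
Its volume is $2^{N+1}H^{N-w}$. It contains a non-zero integer polynomial $P$ of
degree at most $n$. The polynomials $P, xP, \ldots, x^{N-n}P$ show that its first
$N-n+1$ successive minima are $\ll 1$, with constants independent of $H$. By
Minkowski's second theorem, the product of the other $n$ minima is $\gg H^{w-N}$, so
the last one is $\gg H^{\vartheta}$.

By Mahler's duality theorem \cite[Chapter VIII]{Ca}, the product of the last minimum
of ${\cal C}$ and the first minimum of its polar body is $\ll 1$. Hence there is a
non-zero integer point $(y_0,\ldots,y_N)$ with
$|\sum q_iy_i| \ll H^{-\vartheta}$ for all $Q$ in ${\cal C}$. Taking $Q=H^{-w}$ and
$Q=H(x^i-\xi^i)$, we get
$$
|y_0| \ll H^{w-\vartheta}, \qquad |y_0\xi^i-y_i| \ll H^{-1-\vartheta}
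\quad (1 \le i \le N).
$$
Thus $N\,\hl_N(\xi) \ge N(1+\vartheta)/(w-\vartheta)$. As $N$ tends to infinity, the
right-hand side tends to $(1+c/2)^2/(1+c)$, which exceeds $1+c^2/5$.
\end{proof}

\section{Proof of Theorem 1: construction of the Engel series}

We use Roth's theorem, and Siegel's lemma in the following form
\cite[Lemma 2.9.1]{BG}: a system of $L$ homogeneous linear equations in $M>L$
unknowns, with integer coefficients of modulus at most $A$ (where $A \ge 1$), has a
non-zero integer solution with entries of modulus at most $(MA)^{L/(M-L)}$.

Let $m$ be a sufficiently large multiple of $10^{35}$, and put
$$ \eps=10^{-5}, \qquad n=(1+\eps)m . $$
The step from $S_g$ to $S_{g+1}$ involves the following parameters, which depend on
$g$ only through its parity:
$$
\begin{array}{l|cccc}
 & \delta & e & \tau & \eta \\ \hline
g \mbox{ odd}  & 10^{-35} & (1-8\delta)m & 100\,\eps & 0 \\
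g \mbox{ even} & 10^{-7}  & 50\,\eps m   & 0         & 10^{-34}
\end{array}
$$
In both cases we set $d=\delta m$ and $\nu=\eps\delta/10$. The constants implied by
$O$, $\ll$ and $\asymp$ may depend on $m$, but not on $g$. Numerical inequalities
such as $1/m<\nu/2$, which hold for all large $m$, are used without comment.

We begin with the classical Pad\'e approximants to $T^m$ at $T=-1$.

\begin{lemma} \label{pade}
There are $G$ and $R$ in $\Z[T]$, of degree $d$ and vanishing neither at $0$ nor at
$-1$, such that $(1+T)^{2d+1}$ divides $G+T^mR$.
\end{lemma}

\begin{proof}
The divisibility imposes $2d+1$ linear conditions on the $2d+2$ coefficients of two
polynomials $G,R$ of degree at most $d$, so there is a non-zero integer solution. A
Vandermonde determinant shows that a non-zero polynomial with a root of multiplicity
at least $r$ at $-1$ has at least $r+1$ terms. As $d<m$, all $2d+2$ coefficients are
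therefore non-zero. If one of $G,R$ vanished at $-1$, both would. Then
$(G+T^mR)/(1+T)$ would have at most $2d$ terms and be divisible by $(1+T)^{2d}$,
which is impossible.
\end{proof}

Fix such a pair $G,R$ for each parity, and put
$$ \theta = m + \frac{TR'}{R} - \frac{TG'}{G}. $$
The polynomials $T^e$, $(1+T)^{4d}$ and $G$ are pairwise coprime in $\Q[T]$. Hence
there are $W_0,W_1$ in $\Q[T]$, of degree less than $e+5d$ and divisible by $G$, such
that
\begin{equation} \label{crt}
\begin{array}{lll}
W_0 \equiv G/R, & W_1 \equiv 0 & \pmod{T^e}, \\[2pt]
W_0 \equiv -T^m(\theta+1), \quad & W_1 \equiv T^{m+1}(\theta+1) & \pmod{(1+T)^{4d}}.
\end{array}
\end{equation}
In particular,
\begin{equation} \label{band}
RW_0 = G+T^e\rho_0, \qquad RW_1=T^e\rho_1,
\end{equation}
where $\rho_0,\rho_1$ are polynomials of degree less than $6d$. Let $D$ be a common
denominator of the coefficients of $W_0/G$ and $W_1/G$, for both parities. It is also
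a denominator for $W_0,W_1,\rho_0,\rho_1$.

Let $S_1$ be a large multiple of $D$. For odd $g$, put $\alpha_g=1$, $\beta_g=0$ and
$$
\alpha_{g+1}=S_g^d\,R(1/S_g), \qquad \beta_{g+1}=S_g^{9d}\rho_0(1/S_g).
$$
For every $g \ge 1$, put
\begin{equation} \label{rec}
S_{g+1} = S_g^{m+1}\,
\frac{\alpha_g W_0(1/S_g)+\beta_g W_1(1/S_g)}{\alpha_g S_g-\beta_g}.
\end{equation}
In these formulas, and in all that follow, the parameters and polynomials are the
ones attached to the parity of $g$.

\begin{lemma} \label{seq}
If $S_1$ is large enough, then $S_g,\alpha_g,\beta_g$ are integers, $\alpha_g \ne 0$,
and
$$
|\alpha_g|, |\beta_g| \le |S_g|^{\eta}, \qquad |S_{g+1}| \asymp |S_g|^m,
\qquad S_g \mid S_{g+1}
$$
for all $g \ge 1$. Furthermore, for $g \ge 2$, we have
\begin{equation} \label{div}
S_{g-1}^{(1-\tau)m} \ \big| \ \alpha_gS_g-\beta_g .
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction. Since $W_0(0) \ne 0$ and $W_1(0)=0$, the bounds for $\alpha_g$
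and $\beta_g$ imply that $|S_{g+1}| \asymp |S_g|^m$ as soon as $|S_g|$ is large.

Let $g$ be odd, and let $S=S_g$ be a multiple of $D$ of large modulus. Then
$\alpha_{g+1}$ and $\gamma=S^dG(1/S)$ are non-zero integers, and $\beta_{g+1}$ is an
integer. As $W_0/G$ has degree less than $m-4d$, the number
$$ S_{g+1}=S^mW_0(1/S)=\gamma\, S^{m-d}\,(W_0/G)(1/S) $$
is an integer divisible by $\gamma S^d$. Since $m+d-e=9d$, it follows from
(\ref{band}) that
$$ \alpha_{g+1}S_{g+1}-\beta_{g+1}=\gamma S^m . $$
This proves (\ref{div}) for the index $g+1$. It also shows that
$\alpha_{g+1}S_{g+1}-\beta_{g+1}$ divides $S_{g+1}^J$, where $J=m/d=10^{35}$. Moreover,
$\alpha_{g+1}$ and $\beta_{g+1}$ are $\ll |S|^{9d} \ll |S_{g+1}|^{9\delta}$, and
$9\delta<10^{-34}$, so they satisfy the required bounds.

Now let $g$ be even. Then $S_g^{m+1}(\alpha_gW_0+\beta_gW_1)(1/S_g)$ is an integer
divisible by $S_g^{m-e-5d}$, and we have just seen that the denominator in (\ref{rec})
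divides $S_g^J$. As $5d+J \le e$, we conclude that $S_{g+1}$ is an integer divisible by
$S_g^{m-2e}=S_g^{(1-100\eps)m}$. This is (\ref{div}) for the index $g+1$.
\end{proof}

Define $\xi$ by (\ref{xi}) and $t_g$ by (\ref{tg}). Then
$$
t_g(\xi)=\frac{1}{S_g}+\frac{1}{S_gS_{g+1}}+\ldots
=\frac{1}{S_g}+O(|S_g|^{-m-1}).
$$
The leading coefficient of $t_g$ is $S_1\cdots S_{g-1}$. Summing the relations
$\log|S_{i+1}|=m\log|S_i|+O(1)$ over $i<g$, we find that
$(m-1)\log H(t_g)=\log|S_g|+O(g)$. Hence, for large $g$,
\begin{equation} \label{ht}
H(t_g) \le |S_g|^{1/(m-2)}, \qquad H(t_{g+1}) \ll |S_g|^{1+1/(m-2)} .
\end{equation}
Thus $0<|t_g(\xi)| \ll H(t_g)^{-m+2}$, and $\xi$ is transcendental by Roth's theorem.

From now on $g$ is large and of fixed parity. We write $S,\alpha,\beta$ for
$S_g,\alpha_g,\beta_g$, and we set
$$
z=1/S, \qquad t=t_g(\xi), \qquad u=t_{g+1}(\xi), \qquad \sigma=\beta/\alpha,
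$$
$$
\kappa(T)=1-\sigma T, \qquad W=W_0+\sigma W_1, \qquad
\varphi(T)=\frac{T^m\kappa(T)}{W(T)} .
$$
Formula (\ref{rec}) says that $1/S_{g+1}=\varphi(z)$. Therefore
\begin{equation} \label{rel}
|t| \asymp |z|, \qquad |u| \asymp |z|^m, \qquad z=\frac{t}{1+u}, \qquad
u=\varphi(z)+O(|z|^{m^2}).
\end{equation}

Our approximations come from polynomials in two variables $T,U$ that are small at
$(t,u)$. We give the monomial $T^iU^l$ the {\it weight} $l+(i+l)/m$, and we put
$$ V=\alpha(1+U)-\beta T=\alpha(U+\kappa). $$

\begin{lemma} \label{spec}
Let $0 \le \zeta \le 1/2$, and let $f$ be an integer with $0 \le f \le (1-\tau)m$. Let
$\Pi$ be a non-zero element of the ideal of $\Z[T,U]$ generated by $V$ and $(1+T)^f$.
Assume that $\Pi$ has total degree at most $n$, that its monomials have weight at most
$\omega$, and that $H(\Pi) \ll |S|^{\zeta}$. Then, for large $g$,
$$ P(x)=S_{g-1}^{-f}\;\Pi\bigl(t_g(x),t_{g+1}(x)\bigr) $$
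is a non-zero integer polynomial of degree at most $n$, with
$$ H(P) \le |S|^{\omega+\zeta-f/m+4/m}, \qquad |P(\xi)| \le |\Pi(t,u)| . $$
\end{lemma}

\begin{proof}
The substitution sends $V$ to $(\alpha S-\beta)t_g$ and $1+T$ to $S_{g-1}t_{g-1}$, so
$P$ has integer coefficients by (\ref{div}). The bound for its height follows from
(\ref{ht}), from $|S_{g-1}| \asymp |S|^{1/m}$, and from the inequality
$n/(m-2)-n/m \le 3/m$.

Write $\Pi=\sum c_{i,l}T^i(1+U)^l$. The integers $c_{i,l}$ are $\ll |S|^{1/2}$ and are
not all zero. Hence the coefficients $\sum_l c_{r-l,l}S^l$ of $\Pi(T,ST-1)$ are not all
zero. As $t_g$ is not constant, we get $P \ne 0$.
\end{proof}

We say that a pair $(h,v)$ of real numbers is {\it attained} if, for every large $g$ of
the given parity, there is a non-zero integer polynomial $P$ of degree at most $n$
with
$$ H(P) \le |S|^h, \qquad |P(\xi)| \le |S|^{-vm}. $$
Dirichlet's exponent corresponds to $v=(1+\eps)h$. The next three lemmas improve on it,
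first when $h$ is near a small integer, then between two small integers, and finally
when $h$ is large.

\begin{lemma} \label{near}
For every integer $k$ with $1 \le k \le 40$, the pair $(k-\delta/2,\ k+e/m-\eps)$ is
attained.
\end{lemma}

\begin{proof}
Put $\varphi_0=T^m\kappa R/G$. On the complex disc $|T| \le 3|z|$, the first line of
(\ref{crt}) gives $W=G/R+O(|z|^{e-1})$. Hence $\varphi$ is holomorphic there, with
$\varphi \ll |z|^m$ and $\varphi-\varphi_0 \ll |z|^{m+e-1}$. By Cauchy's inequalities,
$$
\varphi' \ll |z|^{m-1}, \qquad \varphi'' \ll |z|^{m-2}, \qquad
\varphi'-\varphi_0' \ll |z|^{m+e-2}
$$
for $|T| \le 2|z|$. Since $z=t-tu+O(|z|^{2m+1})$, Taylor's formula and (\ref{rel}) yield
\begin{equation} \label{taylor}
u=\varphi(t)-u\,t\varphi_0'(t)+O(|z|^{2m+e-1}).
\end{equation}
In particular, $u=\varphi_0(t)+O(|z|^{m+e-1})$. Thus the polynomial
$$
\Pi_1=\alpha\,(UG-T^m\kappa R)=VG-(\alpha-\beta T)(G+T^mR)
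$$
satisfies $\Pi_1(t,u) \ll |z|^{m+e-2}$. By Lemma \ref{pade}, we may apply Lemma
\ref{spec} to it with $f=2d$, $\zeta=\eta$ and $\omega=1+\delta+1/m$. As
$\eta \le \delta/10$, this settles the case $k=1$.

Next, put
$$ E=RG\,\bigl(W+T^m(\kappa\theta-\sigma T)\bigr). $$
Then $D\alpha E$ is an integer polynomial of degree at most $m+2d+1$ and of height
$\ll |S|^\eta$. We have $T\varphi_0'=T^m(\kappa\theta-\sigma T)R/G$, and the value of
$WR/G$ at $t$ is $1+O(|z|^{e-1})$. Multiplying (\ref{taylor}) by $(RGW)(t)$, we see
that the polynomial
$$ \Pi_2=D\alpha^2\,(UE-T^m\kappa RG) $$
satisfies $\Pi_2(t,u) \ll |z|^{2m+e-2}$. Moreover,
$$
\Pi_2=V\cdot D\alpha E-(\alpha-\beta T)\cdot D\alpha\,(E+T^mRG),
$$
and, by the second line of (\ref{crt}), the polynomial
$$ E+T^mRG=RG\,\bigl(W+T^m\kappa\,(\theta+1)\bigr) $$
is divisible by the monic polynomial $(1+T)^{4d}$.

For $2 \le k \le 40$, the polynomial $U^{k-2}\Pi_2$ has total degree at most
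$m+2d+k \le n$, and its value at $(t,u)$ is $\ll |z|^{km+e-2}$. We conclude by Lemma
\ref{spec}, with $f=4d$, $\zeta=2\eta$ and $\omega=k+2\delta+k/m$.
\end{proof}

\begin{lemma} \label{between}
Let $k$ be an integer with $1 \le k \le 40$, and let $y$ be a multiple of $1/m$ with
$0 \le y \le 1-\tau-\eps$. Then the pair
$$ \bigl(k-y+2\nu,\ (1+\eps)k-y-2\nu\bigr) $$
is attained.
\end{lemma}

\begin{proof}
We first express $u$, up to a negligible error, as a power series in $t$. We have
$\varphi(T)=\Phi(T,\sigma T^e)$, where the rational function
$$
\Phi(T,Y)=\frac{T^m-T^{m+1-e}\,Y}{W_0(T)+Y\,T^{-e}W_1(T)}
$$
is holomorphic at the origin, vanishes there, and depends only on the parity of $g$.
By the implicit function theorem, near the origin of ${\mathbb C}^3$ the function
$$ U-\Phi\Bigl(\frac{T}{1+U},\frac{Y}{(1+U)^e}\Bigr) $$
is the product of a non-vanishing holomorphic function and of $U-F(T,Y)$, where $F$ is
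a convergent power series with rational coefficients and $F(0,0)=0$. Evaluating at
$(t,\sigma t^e,u)$ and using (\ref{rel}), we obtain
\begin{equation} \label{series}
u=F(t,\sigma t^e)+O(|z|^{m^2}).
\end{equation}

Put $f=(\eps+y)m$. We look for a polynomial
$$ \Pi=(1+T)^fA_0(T)+VA_1(T)+\ldots+V^kA_k(T), $$
where the $A_i$ are integer polynomials, not all zero, with
$$
\deg A_0 \le n-f, \qquad \deg A_i \le n-k \quad (0<i<k), \qquad \deg A_k \le \eps m .
$$
Such a polynomial is non-zero, because $V$ has degree one in $U$. Its total degree is
at most $n$, and its monomials have weight at most $k+\eps+k/m$. The number of unknown
coefficients is
$$ M=kn-ym-(k-1)^2+2 . $$
We require that the series $\Pi(T,F(T,\sigma T^e))$ vanish at $T=0$ to order at least
$$ L=\lfloor kn-ym-\nu m \rfloor . $$
This gives $L$ linear equations. We have $L \le 41m$ and $M-L \ge \nu m/2$.

The coefficients of these equations are the values of fixed rational polynomials, of
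degree at most $40$ in $(\alpha,\beta)$ and at most $L/e \le 82000$ in $\sigma$. After
clearing denominators, they are integers $\ll |S|^{10^5\eta}$. Since
$L/(M-L) \le 82/\nu$, Siegel's lemma provides a solution with
$$ H(\Pi) \ll |S|^{10^7\eta/\nu} \le |S|^{\nu}. $$
The last inequality holds because $\eta=0$ for odd $g$, while $\eta=10^{-34}$ and
$\nu=10^{-13}$ for even $g$.

On the disc $|T| \le |S|^{-1/e}$ we have $|\sigma T^e| \le |S|^{-1/2}$. For large $g$,
the function $\Pi(T,F(T,\sigma T^e))$ is therefore holomorphic and $\ll |S|^\nu$ on this
disc. Schwarz's lemma and (\ref{series}) give
$$ \Pi(t,u) \ll |S|^{\nu-L(1-1/e)} \le |S|^{-L+10^5}. $$
It remains to apply Lemma \ref{spec} with $\zeta=\nu$ and $\omega=k+\eps+k/m$.
\end{proof}

\begin{lemma} \label{large}
Put $b=\eps m/4$. Let $k$ be an integer with $8 \le k \le m/100$, and set
$j=\lfloor \min(k,b)/8 \rfloor$. Then the pair $(k+2,\ k+j)$ is attained.
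\end{lemma}

\begin{proof}
Writing $Z=T/(1+U)$, we put
$$
\Psi(T,U)=D\alpha\,(1+U)^{m+d+1}\,R(Z)\,\bigl(UW(Z)-Z^m\kappa(Z)\bigr).
$$
This is an integer polynomial of total degree at most $m+d+2$ and of height
$\ll |S|^\eta$, and $\Psi(T,0)$ is not identically zero. By (\ref{rel}), we have
$\Psi(t,u) \ll |S|^{\eta-m^2}$. By (\ref{band}), the exponents of $T$ occurring in $\Psi$
lie in
$$ [0,d] \,\cup\, [e,e+6d] \,\cup\, [m,m+d+1]. $$

Let $k'=\min(k,b)$, and let $B(T,U)$ be an integer polynomial of degree at most $b$ in
$T$ and at most $k'$ in $U$. The exponents of $T$ in $B\Psi$ lie in a fixed set with at
most $8d+4+3b \le 4b$ elements. Hence the vanishing of the coefficients of
$U^{k+1},\ldots,U^{k+j}$ in $B\Psi$ amounts to at most $4bj \le bk'/2$ linear equations
in the $(b+1)(k'+1)$ coefficients of $B$. By Siegel's lemma, there is a solution
$B \ne 0$ with $H(B) \ll |S|^\eta$.

Let $\Pi$ be the sum of the terms of $B\Psi$ of degree at most $k$ in $U$. It is
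non-zero, since the lowest power of $U$ in $B\Psi$ is the same as in $B$. Its height is
$\ll |S|^{2\eta}$, its total degree is at most $m+d+2+2b \le n$, and its monomials have
weight at most $k+1+\eps$. As $U^{k+j+1}$ divides $B\Psi-\Pi$ and $k+j+1<m$, we get
$$ \Pi(t,u) \ll |S|^{2\eta-(k+j+1)m}. $$
Lemma \ref{spec}, with $f=0$ and $\zeta=2\eta$, gives the result.
\end{proof}

We now claim that, for every real number $h$ with $1/200 \le h \le m/100$, one of the
pairs $(h',v)$ in Lemmas \ref{near}, \ref{between} and \ref{large} satisfies
\begin{equation} \label{claim}
h' \le h, \qquad v \ge (1+\eps+10^{-43})\,h .
\end{equation}
When $h \le 40$, the second inequality follows from $v \ge (1+\eps)h+\nu/2$, because
$\nu \ge 10^{-41}$. Since $\tau+2\eps<1/200$, there are three cases to consider.

Suppose first that $h \le 40$ and $k-\delta/2 \le h \le k+\tau+2\eps$ for an integer $k$
with $1 \le k \le 40$. Then $(1+\eps)h \le k+\tau+42\eps$. For both parities we have
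$e/m \ge \tau+50\eps$, so Lemma \ref{near} gives $v \ge (1+\eps)h+7\eps$.

Suppose next that $k-1+\tau+2\eps \le h \le k-\delta/2$ for an integer $k$ with
$1 \le k \le 40$. Let $y$ be the least multiple of $1/m$ with $y \ge k-h+2\nu$. Then
$0 \le y \le 1-\tau-\eps$, and Lemma \ref{between} gives $h' \le h$ and
$$
v \ge (1+\eps)h+\eps(k-h)-4\nu-1/m \ge (1+\eps)h+\nu/2,
$$
since $\eps(k-h) \ge \eps\delta/2=5\nu$.

Suppose finally that $40 \le h \le m/100$. Lemma \ref{large}, with
$k=\lfloor h \rfloor-2$, gives $h' \le h$ and
$$
v \ge h-4+\min\Bigl(\frac{h-3}{8},\frac{\eps m}{32}\Bigr) \ge (1+2\eps)h .
$$
This proves the claim.

The three lemmas involve only finitely many pairs, so all of them are realized as soon
as $g$ exceeds some bound. Since $|S_{g+1}| \asymp |S_g|^m$, every large real number $H$
can be written as $|S_g|^h$ with $g$ large and $1/200 \le h \le m/100$. By
(\ref{claim}), there is then a non-zero integer polynomial $P$ of degree at most $n$
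with
$$ H(P) \le H, \qquad |P(\xi)| \le H^{-n-10^{-43}m}, $$
and $P(\xi) \ne 0$ because $\xi$ is transcendental. Hence
$\hw_n(\xi) \ge n+10^{-43}m$.

For an arbitrary large degree $n'$, let $m$ be the largest multiple of $10^{35}$ such
that $n=(1+\eps)m \le n'$. Then $n'-n \le 2\cdot 10^{35}$, and the corresponding
number $\xi$ satisfies
$$ \hw_{n'}(\xi) \ge \hw_n(\xi) \ge n+10^{-43}m \ge (1+10^{-44})\,n' . $$
This proves Theorem \ref{tm1}.
\qed

\bigskip

\end{document}
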